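\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\KM{\mathbb K}\def\OM{\mathbb O}\def\FM{\mathbb F}\def\EM{\mathbb E}
\def\ZM{\mathbb Z}\def\TM{\mathbb T}
\def\NC{\mathcal N}\def\OC{\mathcal O}\def\PC{\mathcal P}\def\LC{\mathcal L}
\def\EC{\mathcal E}\def\SC{\mathcal S}\def\TC{\mathcal T}
\def\NG{\mathfrak N}\def\CG{\mathfrak C}\def\SG{\mathfrak S}
\def\cG{\mathfrak c}\def\gG{\mathfrak g}\def\zG{\mathfrak z}
\def\Sch{\mathsf S}\def\I{\mathbf I}\def\R{\mathbf R}\def\lR{{}'\mathbf R}
\def\reg{\mathrm{reg}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Irr}{Irr}
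\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\add}{add}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ch}{ch}

\title{Schur algebras of relative Weyl groups\\
and decomposition matrices for the nilpotent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\subsection*{Context and overview}

In his 2007 thesis, Juteau proved that the decomposition matrix of a Weyl group
is a submatrix of the decomposition matrix for equivariant perverse sheaves on
the nilpotent cone \cite[Theorem 6.3.2]{Ju}. He expected the larger matrix to be
that of a Schur algebra, and left open which algebra should be used outside
type $A$ \cite[\S1.11]{Ju}. We identify the right algebras and determine the
whole matrix for every good prime. The argument also proves Mautner's cleanness
conjecture.

\subsubsection*{Decomposition matrices and Schur algebras}

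Let $G$ be a connected complex reductive group, with Weyl group $W$ and
nilpotent cone $\NC$. Let $(\KM,\OM,\FM)$ be a large enough $\ell$-modular
system, and let $\EM$ be any of these three rings. We write $\PC_G(\EM)$ for the
category of $G$-equivariant perverse $\EM$-sheaves on $\NC$. For $\EM=\KM$ or
$\FM$, its simple objects $\IC(a)$ are indexed by the set $\NG_\EM$ of pairs
$a=(\OC,\LC)$ made of an orbit and an irreducible equivariant local system. For
$a\in\NG_\KM$ and $b\in\NG_\FM$, the decomposition number $d_{a,b}$ is the
multiplicity of $\IC(b)$ in a modular reduction of $\IC(a)$.

For a Weyl group $W'$ with standard parabolic subgroups $W'_J$, put
$x_J=\sum_{w\in W'_J}w$ and
\[
\Sch_\EM(W')=\End_{\EM W'}\Big(\bigoplus_J x_J\,\EM W'\Big).
\]
This is the \emph{Schur algebra} of $W'$. It is the specialization at $q=1$ of a
Hecke endomorphism algebra of \cite{DPS}. The indecomposable summands of the
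modules $x_J\OM W'$ are the \emph{Young modules}.

Lusztig's generalized Springer correspondence \cite{Lu1} divides $\NG_\KM$ into
series, indexed by the set $\CG_G$ of cuspidal data $\cG$. The series of $\cG$ is
in bijection with $\Irr\KM W_\cG$, where $W_\cG$ is the relative Weyl group. The
prime $\ell$ is \emph{rather good} if it is good for $G$ and does not divide
$|Z(G)/Z(G)^\circ|$.

\subsubsection*{Perverse sheaves modulo $\ell$: earlier work}

For $GL_n$, Mautner \cite{Ma} confirmed Juteau's expectation: $\PC_G(\EM)$ is the
module category of the classical Schur algebra. His proof uses the affine
Grassmannian and is specific to type $A$. For general $G$, Achar, Henderson,
Juteau and Riche constructed the modular generalized Springer correspondence,
which parametrizes the simple objects of $\PC_G(\FM)$
\cite{AHJR1,AHJR2,AHJR3}. In \cite{AHJR4} they studied Mautner's
\emph{cleanness conjecture}. It says that, for $\ell$ rather good, if
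$b=(\OC,\LC)$ is the reduction of a cuspidal pair over $\KM$, then $\IC(b)$ has
zero stalks outside $\OC$. They proved it for $\ell\nmid|W|$ and in types $A$,
$B_4$, $C_3$, $D_5$ and the exceptional types, and they showed that it implies a
decomposition of the equivariant derived category along Lusztig's series. The
remaining classical cases are recorded as open in \cite{AC}.

\subsubsection*{Main results}

\begin{main}\label{A}
Let $\ell$ be rather good for $G$. There is a torsion-free projective object $P$
of $\PC_G(\OM)$ such that, for $\EM=\KM,\OM,\FM$, the functor $\Hom(\EM P,-)$ is
an equivalence
\[
\PC_G(\EM)\ \simeq\ \bigoplus_{\cG\in\CG_G}\ \mathrm{mod}\text{-}\Sch_\EM(W_\cG).
\]
Moreover, Mautner's cleanness conjecture holds for $G$.
\end{main}

In particular, the conclusions of \cite[Theorem 1.6]{AHJR4} hold
unconditionally. For simply connected quasi-simple $G$ the hypothesis is
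necessary: at any other prime, $\PC_G(\OM)$ does not split along Lusztig's series
(Proposition~\ref{sharp}). The decomposition numbers can nevertheless be obtained
in a wider range.

\begin{main}\label{B}
Let $\ell$ be good for $G$. Then all the numbers $d_{a,b}$ are given by the
formulas of Section~\ref{sec:dec}, in terms of the decomposition numbers of the
classical Schur algebras and the Brauer trees of $W(E_6)$, $W(E_7)$, $W(E_8)$.
\end{main}

The decomposition numbers of the classical Schur algebras cannot be removed from
the answer, since they are the case $G=GL_n$. For an arbitrary prime, we replace
$W$ by its Schur algebra in Juteau's theorem. Let
$\Psi_\KM:\Irr\KM W\to\NG_\KM$ be the Springer correspondence, normalized so that
the trivial representation goes to the regular orbit.

\begin{main}\label{C}
Let $\ell$ be any prime, and assume that $Z(G)$ is connected. There is a
torsion-free projective object $P$ of $\PC_G(\OM)$ with
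$\End(P)\simeq\Sch_\OM(W)$. There is an injection $\Psi_\FM$ from the set of
isomorphism classes of Young modules of $W$ to $\NG_\FM$ such that
\[
d_{\Psi_\KM(E),\Psi_\FM(Y)}=[\KM Y:E],\qquad
d_{a,\Psi_\FM(Y)}=0\ \text{ if $a$ is not in the image of $\Psi_\KM$.}
\]
If all simple factors of $G$ have type $A_n$, $B_2$ or $B_3$, then $P$ is a
generator.
\end{main}

Juteau's theorem is the case where $Y$ is projective, up to the twist by the sign
character between his normalization and ours.

\subsection*{Detailed contents}

Section~\ref{sec:prelim} collects the results we quote. In
Section~\ref{sec:schur} we show that Schur algebras of Weyl groups have finite
global dimension in good characteristic. In Section~\ref{sec:inv} we consider the
invariants of parabolic subgroups of $W_\cG$ in a sheaf induced from a cuspidal
one. Their endomorphism algebra is $\Sch_\OM(W_\cG)$, and this gives
Theorem~\ref{C}. The use of the Springer sheaf and of induced constant sheaves as
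projective objects goes back to \cite{AHJR0,AHJR3}.

Section~\ref{sec:main} proves Theorem~\ref{A} by induction on the rank. Outside
type $A$, the projective objects induced from proper Levi subgroups have an
endomorphism algebra of finite global dimension. This forces every non-cuspidal
simple object to have a \emph{finite} resolution by summands of induced objects.
It is therefore orthogonal to the cuspidal ones, and cleanness follows. The proof
uses neither the geometric Satake equivalence nor the classification of modular
cuspidal pairs.

Section~\ref{sec:dec} contains the explicit matrices. They resemble those of
finite classical groups at linear primes \cite{GH}. In Section~\ref{sec:tables}
we complete Juteau's tables for $SO_5$ and $SO_7$ at $\ell=2$.

\subsection*{Perspectives}

One would like to know the whole matrix at bad primes too, and we do not achieve
this in general. There Theorem~\ref{C} gives the columns indexed by Young modules.
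Proposition~\ref{sharp} shows that, for simply connected quasi-simple groups, a
complete answer must link different Lusztig series.

\section{Perverse sheaves on the nilpotent cone}\label{sec:prelim}

\subsection{Context}

As in \cite{AHJR1}, we use the classical topology. The field $\KM$ is a finite
extension of $\mathbb Q_\ell$ with ring of integers $\OM$, uniformizer $\varpi$
and residue field $\FM$. Both fields split all the finite groups that occur. We
write $D_G(\EM)$ for the equivariant derived category of $\NC$, and $\KM(-)$,
$\FM(-)$ for derived extension of scalars. Over $\OM$ we use the perversity $p$
of \cite[Chapter 1]{Ju}. Let $r$ be the rank of $G$, and let $2\nu=\dim\NC$.

The decomposition matrix is block triangular \cite[\S\S1.10--1.11]{Ju}: the
number $d_{(\OC,\LC),(\OC',\LC')}$ is zero unless $\OC'\subset\overline\OC$, and
for $\OC'=\OC$ it is a decomposition number of the component group $A_G(x)$,
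$x\in\OC$. The prime $\ell$ is rather good if and only if it divides no
$|A_G(x)|$, and it is then rather good for all Levi subgroups
\cite[Lemmas 2.1, 2.2]{AHJR4}. In that case reduction of local systems identifies
$\NG_\KM$ with $\NG_\FM$, and the decomposition matrix is unitriangular.

Two objects $A,B$ are \emph{orthogonal} if $\Hom(A,B[i])=\Hom(B,A[i])=0$ for all
$i$. Each simple object has a central character, which is a character of
$Z(G)/Z(G)^\circ$. Simple objects with distinct central characters are orthogonal
\cite[Appendix A]{AHJR4}.

\subsection{Lattices}

A \emph{lattice} is a torsion-free object $A$ of $\PC_G(\OM)$. Equivalently, it
is an object of $D_G(\OM)$ such that $\FM A$ is perverse. It has the same support
as $\KM A$. A subobject $A'\subset A$ is \emph{saturated} if $A/A'$ is a lattice,
that is, if $\FM A'\to\FM A$ is injective. Morphism groups in $D_G(\OM)$ are
finitely generated and commute with $\KM(-)$, and there are exact sequences
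\begin{equation}\label{uc}
0\to\FM\otimes\Hom(A,B[i])\to\Hom(\FM A,\FM B[i])\to\Hom(A,B[i+1])[\varpi]\to0 .
\end{equation}

\begin{lem}\label{lattice}
Let $A$ and $B$ be lattices.
\begin{enumerate}
\item[(i)] If $\FM A$ is injective, then $\Ext^1(B,A)=0$.
\item[(ii)] If $\FM A$ is projective, then $A$ is projective and
$\FM\otimes\Hom(A,B)=\Hom(\FM A,\FM B)$. If moreover $A$ is indecomposable, then
$\FM A$ has a simple top $\SC$, which determines $A$, and
$[\FM B:\SC]=\dim\Hom(\KM A,\KM B)$.
\item[(iii)] If $\FM A$ is a projective generator, then $\Hom(\EM A,-)$ is an
equivalence from $\PC_G(\EM)$ to $\mathrm{mod}\text{-}(\EM\otimes\End A)$ for
$\EM=\KM,\OM,\FM$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{uc} with $i=1$ and Nakayama's lemma. In (ii), the
same argument gives $\Ext^1(A,B)=0$, and then \eqref{uc} with $i=0$ gives the
formula for $\Hom$. An object $N$ killed by $\varpi$ is a perverse $\FM$-sheaf,
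and $\Ext^1_\OM(A,N)=\Ext^1_\FM(\FM A,N)=0$. Every object is an iterated
extension of such objects and a lattice, so $A$ is projective. The other
assertions of (ii) follow by lifting idempotents and isomorphisms, and by
comparing ranks.

For (iii), let $N$ be the cokernel of the evaluation map
$\Hom(A,N_0)\otimes A\to N_0$, for some object $N_0$. Since $A$ is projective,
$\Hom(\FM A,N/\varpi N)=0$. So $N=\varpi N$, and $N=0$. Thus $A$ is a projective
generator, and so is $\KM A$.
\end{proof}

\subsection{Induction and restriction}

Fix a Borel subgroup and a maximal torus $T$ in it. For a standard Levi subgroup
$M$, the standard parabolic subgroup gives adjoint functors
\[
\lR_M^G\ \dashv\ \I_M^G\ \dashv\ \R_M^G
\]
between $D_M(\EM)$ and $D_G(\EM)$. They are $t$-exact and transitive, they
commute with $\KM(-)$ and $\FM(-)$, and they preserve central characters
(\cite[\S2]{AHJR1}, \cite[Appendix A]{AHJR4}; exactness over $\OM$ follows from
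exactness over $\FM$ by d\'evissage). Hence $\I_M^G$ preserves projective and
injective objects, and $\lR_M^G$ preserves projective objects.

A simple object is \emph{cuspidal} if it is killed by $\R_M^G$ for all $M\neq G$,
or equivalently by all the $\lR_M^G$ \cite[Proposition 2.1]{AHJR1}. Cuspidal
pairs lie on distinguished orbits \cite[Proposition 2.6]{AHJR2}. Every simple
object is a quotient of an object induced from a cuspidal one
\cite[Corollary 2.7]{AHJR1}.

\subsection{Cuspidal data}

Let $\CG_G$ be the set of triples $\cG=(L,\OC_L,\EC)$, where $L$ is a standard
Levi subgroup and $(\OC_L,\EC)$ is a cuspidal pair for $L$ \emph{over $\KM$}. Put
$W_\cG=N_G(L)/L$. We use the following results of Lusztig
\cite[6.5, 9.2, \S\S10--15]{Lu1}; see also \cite{LS} and \cite[Theorem 5]{Lu2}.

\begin{enumerate}
\item[(L1)] The group $W_\cG$ fixes $(\OC_L,\EC)$. It is a Weyl group, and its
standard parabolic subgroups $W_{\cG,J}$ are the groups $N_M(L)/L$ for the
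standard Levi subgroups $M\supset L$.
\item[(L2)] The objects $\I_L^G\IC(\OC_L,\EC)$ are semisimple. Each simple object
of $\PC_G(\KM)$ occurs in exactly one of them.
\item[(L3)] The support of $\I_L^G\IC(\OC_L,\EC)$ is the closure of the induced
orbit. Exactly one constituent has this support, and it has multiplicity one. We
call it the \emph{leading} constituent.
\item[(L4)] Distinct cuspidal pairs of $G$ have distinct central characters. If
$G$ is semisimple, the Fourier transform fixes each cuspidal simple object.
\item[(L5)] Let $G$ be quasi-simple, not of type $A$, and let $L\ne G$. If $G$ is
classical, then $W_\cG$ has type $B_m$ ($m\geq1$) or $D_m$. If $G$ is exceptional,
then $W_\cG=W$, or $W_\cG$ has type $G_2$ (for $E_6$) or $F_4$ (for $E_7$).
\item[(L6)] For $SL_n$ there is exactly one datum for each central character
$\chi$. If $\chi$ has order $e$, then $L=S(GL_e^{n/e})$, the orbit $\OC_L$ is
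regular, and $W_\cG=\SG_{n/e}$. The Specht module $S^\mu$ corresponds to
$(\OC_{e\mu},\chi)$.
\end{enumerate}

In (L6), $(\OC_\lambda,\chi)$ denotes the rank one local system with central
character $\chi$ on the orbit of Jordan type $\lambda$. Over $\KM$ or $\FM$, it
exists if and only if the order of $\chi$ divides all the parts of $\lambda$, and
every pair for $SL_n$ has this form.

\section{Schur algebras of Weyl groups}\label{sec:schur}

The algebra $\Sch_\EM(W')$ has a basis indexed by double cosets, so it commutes
with extension of scalars. For $W'=\SG_n$ it is Morita equivalent to the
classical Schur algebra $S(n,n)$, which has finite global dimension over $\FM$.
The Young modules $Y^\mu$ of $\SG_n$ are indexed by partitions of $n$, and
\[
[\KM Y^\mu:S^\lambda]=[\lambda:\mu],
\]
where $[\lambda:\mu]$ denotes the multiplicity of the simple $GL_n$-module
$L(\mu)$ in the Weyl module of highest weight $\lambda$. See \cite{Do} for these
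facts. We put $[\lambda:\mu]=0$ if $|\lambda|\ne|\mu|$.

We say that a parabolic subgroup has \emph{type $A$} if it is a product of
symmetric groups, possibly trivial.

\begin{lem}\label{sylow}
Let $G$ be quasi-simple, not of type $A$, let $\ell$ be good, and let
$\cG\in\CG_G$ with $L\ne G$. Then $W_\cG$ has a proper standard parabolic
subgroup of type $A$ and of index prime to $\ell$.
\end{lem}

\begin{proof}
We go through (L5). In types $B_m$ and $D_m$, the prime $\ell$ is odd and we take
$\SG_m$. For $E_6$ and $E_7$ with $\ell=5$ we take $\SG_5$. For $E_7$ and $E_8$
with $\ell=7$ we take $\SG_7$. In all other cases $\ell\nmid|W_\cG|$, and we take
the trivial subgroup.
\end{proof}

\begin{prop}\label{gldim}
If $W'$ has a standard parabolic subgroup $H$ of type $A$ and of index prime to
$\ell$, then $\Sch_\FM(W')$ has finite global dimension.
\end{prop}

\begin{proof}
Let $U=\bigoplus_Jx_J\FM W'$, and let $U_H$ be the corresponding module for $H$.
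Write $\add U$ for the category of summands of finite sums of copies of $U$. We
have $\Ind U_H\in\add U$. We also have $\Res U\in\add U_H$, by Mackey's formula
and because intersections of parabolic subgroups are parabolic.

Let $N$ be a finite-dimensional $\FM W'$-module. The algebra $\Sch_\FM(H)$ is
Morita equivalent to a tensor product of classical Schur algebras, so it has
finite global dimension. Hence there is a bounded complex $Q_\bullet\to\Res N$,
with $Q_i\in\add U_H$, which becomes exact under $\Hom(U_H,-)$. Since
$\Hom(U,\Ind -)=\Hom(\Res U,-)$, the complex $\Hom(U,\Ind Q_\bullet)$ is a finite
projective resolution of $\Hom(U,\Ind\Res N)$. As $N$ is a summand of
$\Ind\Res N$, the module $\Hom(U,N)$ has finite projective dimension.

We conclude by Auslander's argument. A morphism between finitely generated
projective $\Sch_\FM(W')$-modules comes from a morphism $f$ in $\add U$, and its
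kernel is $\Hom(U,\ker f)$. So every simple module has a second syzygy of finite
projective dimension.
\end{proof}

\section{Invariants in induced sheaves}\label{sec:inv}

In this section $\ell$ is arbitrary.

\subsection{The action of the relative Weyl group}

\begin{defi}
A datum $\cG=(L,\OC_L,\EC)$ has \emph{defect zero} if there is a lattice $C_\cG$
in $\PC_L(\OM)$ such that $\KM C_\cG\simeq\IC(\OC_L,\EC)$ and $\FM C_\cG$ is
simple, projective and injective. We then put $X_\cG=\I_L^GC_\cG$.
\end{defi}

Any lattice $C'$ with $\KM C'\simeq\KM C_\cG$ and $\FM C'$ simple is isomorphic
to $C_\cG$. Indeed, a morphism between them which is not divisible by $\varpi$
has nonzero reduction, by \eqref{uc}.

The object $X_\cG$ is a lattice, and $\FM X_\cG$ is projective and injective. The
principal datum, with $L=T$, has defect zero for every $\ell$, and its $X_\cG$ is
the Springer sheaf. We add a superscript $M$ to objects defined for a Levi
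subgroup $M\supset L$ in place of $G$.

The next result is an integral form of \cite[Theorem 9.2]{Lu1}; compare
\cite[Theorem 3.1]{AHJR2}.

\begin{prop}\label{action}
If $\cG$ has defect zero, then $W_\cG$ acts on $X_\cG$ in such a way that:
\begin{enumerate}
\item[(i)] $\OM W_\cG\to\End(X_\cG)$ is an isomorphism;
\item[(ii)] the action on the leading constituent of $\KM X_\cG$ is trivial;
\item[(iii)] if $M\supset L$ corresponds to $J$, there is a
$W_{\cG,J}$-equivariant isomorphism $\I_M^GX^M_\cG\simeq X_\cG$.
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $\cG$ from $C$ and $X$. Let $\zG$ be the centre of the Lie
algebra of $L$. Let $\TM$ be the Fourier--Sato transform, and let $\underline\I$
be induction on Lie algebras. The isomorphism $\TM\,\I\simeq\underline\I\,\TM$ of
\cite[Corollary 2.10]{AHJR1} is a formal consequence of base change, and holds
over $\OM$. The transform of $C$ on the derived Lie algebra of $L$ is a lattice
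with simple reduction. By (L4) it is a lattice in $\KM C$, so it is isomorphic to
$C$. Hence
\[
\TM X\simeq\widetilde X:=\underline\I_L^G\big(C\boxtimes\OM_\zG[\dim\zG]\big).
\]

Let $\zG^\circ\subset\zG$ be the set of elements with centralizer $L$, and put
$\Sigma=G\cdot(\OC_L+\zG^\circ)$. The map
$\pi:G\times^L(\OC_L+\zG^\circ)\to\Sigma$ is a Galois covering with group $W_\cG$.
The restriction of $\widetilde X$ to $\Sigma$ is a shift of $\pi_*\widetilde\EC$,
where $\widetilde\EC$ is the $\OM$-local system defined by $C|_{\OC_L}$. Both
$\KM\widetilde X$ and $\FM\widetilde X$ are the intermediate extensions of their
restrictions to $\Sigma$ \cite[Proposition 2.17, Corollary 2.18]{AHJR1}. So the
map of free $\OM$-modules
\[
\End(X)\simeq\End(\widetilde X)\longrightarrow
\End(\pi_*\widetilde\EC)=\bigoplus_{w\in W_\cG}\Hom(w^*\widetilde\EC,\widetilde\EC)
\]
is bijective over $\KM$ and, by \eqref{uc}, injective modulo $\varpi$. It is
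therefore bijective.

The right-hand side is a $W_\cG$-graded algebra. By (L1), $w^*\widetilde\EC$ and
$\widetilde\EC$ are lattices in the same absolutely irreducible local system, and
their reductions are irreducible. So each homogeneous component is free of rank
one and generated by a unit. The action on the leading constituent is a
homomorphism $\varepsilon:\End(X)\to\OM$. Let $\theta_w$ be the unique element of
degree $w$ with $\varepsilon(\theta_w)=1$. It generates its component, and
$\theta_v\theta_w=\theta_{vw}$. This proves (i) and (ii).

For (iii), we identify $\I_M^GX^M$ with $X$ by applying $\TM^{-1}$ to the
transitivity isomorphism $\underline\I_M^G\widetilde X^M\simeq\widetilde X$. The
covering $\pi$ factors as
\[
G\times^L(\OC_L+\zG^\circ)\longrightarrow
G\times^M\big(M\cdot(\OC_L+\zG^\circ)\big)\longrightarrow\Sigma ,
\]
and the first map is Galois with group $W_{\cG,J}$. Over $\Sigma$, the induction
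of $\widetilde X^M$ and of its endomorphisms is the direct image by the second
map. Hence $\I_M^G:\End(X^M)\to\End(X)$ preserves degrees.

Finally, induction of orbits adds $\dim G-\dim M$ to dimensions. So the
non-leading constituents of $\KM X^M$ induce to objects whose support is smaller
than that of $\KM X$. The leading constituent of $\KM X$ thus lies in the
induction of the leading constituent of $\KM X^M$. This gives
$\varepsilon\circ\I_M^G=\varepsilon^M$, and so $\I_M^G(\theta^M_w)=\theta_w$.
\end{proof}

We label a constituent $A$ of $\KM X_\cG$ by the irreducible representation
$\Hom(\KM X_\cG,A)$ of $W_\cG$. The constructions by Fourier transform and by
restriction differ only by the sign character \cite[\S3]{EM}. With the
normalization (ii), our labels are therefore Lusztig's.

\subsection{The objects $P_{\cG,J}$}

For $\cG$ of defect zero, let
\[
P_{\cG,J}=(X_\cG)^{W_{\cG,J}},\qquad \Gamma_\cG=(X_\cG)^{W_\cG}
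\]
be the subobjects of invariants. They are saturated, being kernels of morphisms
to sums of copies of $X_\cG$. In particular $\Gamma_\cG$ is the unique saturated
subobject of $X_\cG$ such that $\KM\Gamma_\cG$ is the leading constituent. By
Proposition~\ref{action}(iii) and the exactness of induction,
\begin{equation}\label{induced}
P_{\cG,J}\simeq\I_M^G\,\Gamma^M_\cG\qquad\text{if $M$ corresponds to $J$.}
\end{equation}

\begin{prop}\label{end}
The functor $\Hom(X_\cG,-)$ sends $P_{\cG,J}$ to $x_J\OM W_\cG$ and is fully
faithful on these objects. Hence
$\End\big(\bigoplus_JP_{\cG,J}\big)\simeq\Sch_\OM(W_\cG)$. If $\cG'\ne\cG$ also has
defect zero, then $\Hom(P_{\cG,I},P_{\cG',J})=0$.
\end{prop}

\begin{proof}
Drop the index $\cG$ from $X$ and $P$, and put $\Lambda=\OM W_\cG=\End(X)$. Then
$\Hom(X,P_J)$ is the set of $W_{\cG,J}$-invariants of $\Lambda$ on the left,
which is $x_J\Lambda$.

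Since $X/P_I$ is a lattice and $\FM X$ is injective, Lemma~\ref{lattice}(i) shows
that every morphism $P_I\to X$ is the restriction of some $u\in\Lambda$. We have
$\KM P_I=x_I\KM X$. So $u$ vanishes on $P_I$ if and only if $ux_I=0$. Applying
this to $(w-1)u$ for $w\in W_{\cG,J}$, we see that $u$ maps $P_I$ into $P_J$ if
and only if $ux_I\in x_J\Lambda$. Therefore
\[
\Hom(P_I,P_J)\simeq\Lambda x_I\cap x_J\Lambda\simeq\Hom_\Lambda(x_I\Lambda,x_J\Lambda),
\]
and the composite is the map induced by $\Hom(X,-)$. The last assertion holds over
$\KM$ by (L2), and hence for lattices.
\end{proof}

Thus each Young module $Y$ of $W_\cG$ corresponds to an indecomposable summand
$P_Y$ of some $P_{\cG,J}$. The object $\KM P_Y$ is semisimple, and the constituent
labelled by $E$ has multiplicity $[\KM Y:E]$ in it. Lemma~\ref{lattice}(ii) gives
the following.

\begin{cor}\label{column}
Suppose that $\FM P_Y$ is projective, and let $\IC(b)$ be its top. Then $b$
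determines $Y$. We have $d_{a,b}=[\KM Y:E]$ if $a$ is the pair labelled by $E$ in
the series of $\cG$, and $d_{a,b}=0$ if $a$ is not in this series.\qed
\end{cor}

\subsection{The principal series: proof of Theorem~\ref{C}}

Let $\cG$ be the principal datum, and assume that $Z(G)$ is connected. We claim
that $\Gamma_\cG=\OM_\NC[2\nu]$ and that $\FM\Gamma_\cG$ is projective.

Let $i:\NC\to\gG$ be the inclusion. Since $\NC$ is defined by $r$ equations,
$i^*[-r]$ is left $t$-exact \cite[4.1.10]{BBD}. In particular $\FM_\NC[2\nu]$ is
perverse. The simple object $\FM_\gG[\dim\gG]$ embeds, by adjunction, in the
Grothendieck--Springer sheaf. Applying $i^*[-r]$, we find that
$\FM_\NC[2\nu]\to\FM X_\cG$ is injective. So $\OM_\NC[2\nu]$ is a saturated
subobject of $X_\cG$.

Let $j$ be the inclusion of the regular orbit. Its complement has codimension at
least two, so the perverse sheaf $\EM_\NC[2\nu]$ is ${}^pj_!\,\EM[2\nu]$
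\cite[\S1.4]{Ju}. Over $\KM$ this object has simple top and lies in the semisimple
object $\KM X_\cG$, so it is the leading constituent. Hence
$\Gamma_\cG=\OM_\NC[2\nu]$. Over $\FM$ it is projective, because ${}^pj_!$ is left
adjoint to the exact functor $j^*$ and $A_G(x_\reg)=1$. This proves the claim.

The claim applies to all Levi subgroups, whose centres are also connected. By
\eqref{induced}, all the $\FM P_{\cG,J}$ are projective. Put
$P=\bigoplus_JP_{\cG,J}$, and let $\Psi_\FM(Y)$ be the label of the top of
$\FM P_Y$. Proposition~\ref{end} and Corollary~\ref{column} give all but the last
assertion of Theorem~\ref{C}.

In types $A_n$, $B_2$ and $B_3$, the only distinguished orbit of a Levi subgroup
$M$ is the regular one. So a cuspidal object for $M$ is a quotient of
$\FM\Gamma^M_\cG$, and every simple object of $\PC_G(\FM)$ is a quotient of
$\FM P$. We conclude by Lemma~\ref{lattice}(iii).\qed

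\section{Rather good primes}\label{sec:main}

\begin{theo}\label{gen}
Let $\ell$ be rather good for $G$.
\begin{enumerate}
\item[(a)] Every $\cG\in\CG_G$ has defect zero, and $\FM C_\cG$ is clean.
\item[(b)] The sum of all the $\FM P_{\cG,J}$ is a projective generator of
$\PC_G(\FM)$.
\end{enumerate}
\end{theo}

Theorem~\ref{A} follows from this by taking $P=\bigoplus_{\cG,J}P_{\cG,J}$ and
applying Proposition~\ref{end} and Lemma~\ref{lattice}(iii). We prove
Theorem~\ref{gen} by induction on the semisimple rank. For a torus it is clear.

\subsection{Reductions}

\begin{lem}\label{clean}
Let $\ell$ be rather good. Let $\LC$ be a torsion-free equivariant $\OM$-local
system on an orbit $j:\OC\to\NC$, with $\FM\LC$ irreducible. Suppose that
$\SC=\IC(\OC,\FM\LC)$ is orthogonal to all other simple objects. Then $\SC$ is
clean, projective and injective, and it is the reduction of a lattice in
$\IC(\OC,\KM\LC)$.
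\end{lem}

\begin{proof}
Let $i$ be the inclusion of $\overline\OC\setminus\OC$. The object $i_*i^*\SC$ is
an iterated extension of shifts of simple objects other than $\SC$. So the
adjunction map $\SC\to i_*i^*\SC$ is zero, and $i^*\SC=0$. Dually, $i^!\SC=0$.
Hence $\Ext^1(\SC,\SC)$ is an $\Ext^1$ group for $\FM A_G(x)$, and it vanishes.
So $\SC$ is projective and injective. Finally,
$j_!\LC[\dim\OC]\to j_*\LC[\dim\OC]$ is an isomorphism, because its reduction is
one. This object is the required lattice.
\end{proof}

We now reduce to quasi-simple groups. Replacing $G$ by $G/Z(G)^\circ$ does not
change $\PC_G(\EM)$, so assume that $G$ is semisimple. Let $G'$ be the quotient of
its simply connected cover by the Sylow $\ell$-subgroup of the centre. Then $G'$
is a product of quasi-simple groups, and $\ell$ is rather good for each of them.
As $\ell\nmid|Z(G)|$, there is an isogeny $G'\to G$, whose kernel has order prime
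to $\ell$. So $\PC_G(\EM)$ is the direct factor of $\PC_{G'}(\EM)$ on which this
kernel acts trivially.

The characterization of $\Gamma_\cG$ as a saturated subobject, together with
\eqref{induced}, shows that the $P_{\cG,J}$ are compatible with isogenies and with
external products. The simple objects for a product of groups are external
products of simple objects. By the K\"unneth formula, external products of
projective, injective or clean objects have the same property.

We may therefore assume that $G$ is quasi-simple, and that the theorem holds for
its proper Levi subgroups. We then know the following.

\begin{enumerate}
\item[$(*)$] Every $\cG$ with $L\ne G$ has defect zero. If $W_{\cG,J}\ne W_\cG$,
then $\FM P_{\cG,J}$ is projective and is induced from a proper Levi subgroup.
Every non-cuspidal simple object of $\PC_G(\FM)$ is a quotient of one of these
objects.
\end{enumerate}

For the last statement, choose $M\ne G$ with $\R_M^G\SC\ne0$. Then (b) for $M$
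gives a nonzero map from some $\FM P^M_{\cG,J}$ to $\R^G_M\SC$, and we use
adjunction and \eqref{induced}.

\subsection{Type $A$}

Let $G$ be a quotient of $SL_n$. Fix a central character $\chi$, and let $\cG$ be
the corresponding datum. Let $\LC$ be the rank one $\OM$-local system with central
character $\chi$ on the regular orbit $j:\OC_\reg\to\NC$. This is the only
distinguished orbit. So $\SC_\reg=\IC(\OC_\reg,\FM\LC)$ is the only simple object
with central character $\chi$ that can be cuspidal.

If $L=G$, then $\chi$ has order $n$, and $\SC_\reg$ is the only simple object with
this central character. Lemma~\ref{clean} gives (a) and (b) for $\chi$.

Suppose that $L\neq G$. The object $\Delta={}^pj_!\,\FM\LC[2\nu]$ is projective,
with top $\SC_\reg$. By $(*)$ it is enough to prove that
$\FM\Gamma_\cG\simeq\Delta$. By (L3) and (L6), both $\Gamma_\cG$ and $X_\cG$
restrict to $\LC[2\nu]$ on $\OC_\reg$. Hence $\Hom(\Delta,\FM X_\cG)$ is
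one-dimensional. It is spanned by a morphism $\varphi$ which factors through
$\FM\Gamma_\cG$ and is an isomorphism over $\OC_\reg$.

We show that $\varphi$ is injective. Otherwise its kernel contains a simple object
$\SC$. This object is supported outside $\OC_\reg$, so it is not cuspidal. Choose
$M\ne G$ with $\lR_M^G\SC\ne0$. This is a subobject of the projective object
$\lR_M^G\Delta$. By (b) for $M$, the latter embeds in a sum of objects
$\FM X^M_{\cG'}$. By adjunction, $\SC$ embeds in some $\FM X_{\cG'}$, and central
characters force $\cG'=\cG$. Since $\FM X_\cG$ is injective, this embedding
extends to a morphism $\Delta\to\FM X_\cG$. The extension is a multiple of
$\varphi$, so it kills $\SC$, a contradiction.

Thus $\Delta\subset\FM\Gamma_\cG$. On the other hand, ${}^pj_{!*}\LC[2\nu]$ is a
lattice in $\KM\Gamma_\cG$, so its reduction has the same length as
$\FM\Gamma_\cG$. This reduction has no nonzero quotient supported outside
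$\OC_\reg$, so it is a quotient of $\Delta$. Comparing lengths, we get
$\Delta=\FM\Gamma_\cG$.

\subsection{The other types}

Let $\cG$ be a datum with $L\ne G$, and let $W_{\cG,J}$ be given by
Lemma~\ref{sylow}. The sum over coset representatives defines a morphism
$P_{\cG,J}\to\Gamma_\cG$. Its restriction to $\Gamma_\cG$ is multiplication by the
index, which is a unit. So $\Gamma_\cG$ is a summand of $P_{\cG,J}$. By $(*)$, the
object
\[
Q=\bigoplus_{\cG:\,L\ne G}\ \bigoplus_J\ \FM P_{\cG,J}
\]
is therefore projective, and it is a sum of summands of objects induced from
proper Levi subgroups. By Lemma~\ref{lattice}(ii) and Proposition~\ref{end},
\[
\End(Q)\simeq\prod_{\cG:\,L\ne G}\Sch_\FM(W_\cG).
\]
This algebra has finite global dimension, by Lemma~\ref{sylow} and
Proposition~\ref{gldim}.

\begin{prop}\label{orth}
Every non-cuspidal simple object of $\PC_G(\FM)$ is orthogonal to every cuspidal
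simple object.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the class of perverse sheaves that are orthogonal to all
cuspidal simple objects. It is stable under summands and under cokernels of
injective morphisms. By adjunction it contains all objects induced from proper
Levi subgroups, so it contains $\add Q$.

We make the following observation: if $N\in\mathcal A$ and $N'\subset N$ satisfies
$\Hom(Q,N')=0$, then $N'=0$. Indeed, a simple subobject of $N'$ is not a quotient
of $Q$, so it is cuspidal by $(*)$. But $N$ has no cuspidal subobject.

Let $\SC$ be simple and not cuspidal. The $\End(Q)$-module $\Hom(Q,\SC)$ is
nonzero and has a finite projective resolution. This resolution is the image under
$\Hom(Q,-)$ of a complex
\[
0\to Q_n\to\dots\to Q_1\to Q_0\to\SC\to0,\qquad Q_i\in\add Q .
\]
Since $\Hom(Q,-)$ is exact, it kills the homology objects of this complex. Let
$N_i$ be the cokernel of $Q_{i+1}\to Q_i$, so that $N_n=Q_n\in\mathcal A$.

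Suppose that $N_i\in\mathcal A$, with $i\geq1$. The kernel of $N_i\to Q_{i-1}$ is
a homology object, so it is zero by the observation. The exact sequence
$0\to N_i\to Q_{i-1}\to N_{i-1}\to0$ then gives $N_{i-1}\in\mathcal A$. By
descending induction, $N_0\in\mathcal A$. The map $N_0\to\SC$ is injective by the
observation again, and it is nonzero because $\Hom(Q,\SC)\ne0$. Hence
$\SC\simeq N_0\in\mathcal A$.
\end{proof}

It follows that $\PC_G(\FM)$ is the direct sum of the Serre subcategories
generated by the cuspidal and by the non-cuspidal simple objects. For $L\ne G$,
the object $\FM X_\cG$ has no cuspidal quotient. So it has no cuspidal composition
factor.

Now let $a\in\NG_\KM$, and let $\bar a\in\NG_\FM$ be its reduction, so that
$d_{a,\bar a}=1$. If $a$ is not cuspidal, then $\IC(\bar a)$ is a composition
factor of some $\FM X_\cG$ with $L\ne G$, so $\bar a$ is not cuspidal. If $a$ is
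cuspidal, the functors $\R_M^G$ with $M\neq G$ kill any lattice in $\IC(a)$, hence
also its reduction, so $\bar a$ is cuspidal.

The cuspidal pairs over $\FM$ are thus the reductions of those over $\KM$. By (L4),
and because $\ell\nmid|Z(G)|$, they have distinct central characters. Together
with Proposition~\ref{orth}, this shows that each cuspidal simple object is
orthogonal to all other simple objects. Lemma~\ref{clean} now gives (a) for the
data with $L=G$. For these data, the only object $P_{\cG,J}$ is $C_\cG$. Adding
their reductions to $Q$ gives a projective generator, which is (b). This completes
the proof of Theorems~\ref{gen} and~\ref{A}.\qed

\subsection{The hypothesis is necessary}

\begin{prop}\label{sharp}
Let $G$ be simply connected and quasi-simple, and suppose that $\ell$ is not rather
good. Then there are $a,a'\in\NG_\KM$ in different Lusztig series, and
$b\in\NG_\FM$, such that $d_{a,b}\ne0$ and $d_{a',b}\ne0$.
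\end{prop}

\begin{proof}
It suffices to find two irreducible characters of some $A_G(x)$ which have a
common modular constituent and give pairs in different series. If $\ell$ divides
$|Z(G)|$, take $x$ regular, so that $A_G(x)=Z(G)$. Then take the trivial character
and a character of order $\ell$.

Otherwise $\ell$ is bad and $G$ has type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. Then
$G$ has a cuspidal pair $(x,\rho)$ with $\rho$ of degree one, where $A_G(x)$ is
respectively $\SG_3$, $\SG_4$, $\ZM/6$, $\ZM/2\times\SG_3$ or $\SG_5$
\cite[\S15]{Lu1}. In each case $\ell$ divides $|A_G(x)|$. So the projective cover
of the reduction of $\rho$ has an ordinary constituent $\rho'\ne\rho$. As
$\ell\nmid|Z(G)|$, the characters $\rho$ and $\rho'$ have the same central
character. By (L4), the pair $(x,\rho')$ is not cuspidal.
\end{proof}

\section{Decomposition matrices}\label{sec:dec}

We now prove Theorem~\ref{B}. The decomposition matrix for $G$ is a submatrix of
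the one for the simply connected cover of $G/Z(G)^\circ$. The latter is the
Kronecker product of the matrices of the quasi-simple factors. Outside type $A$,
good primes are rather good for a quasi-simple group. So it is enough to treat
rather good primes, and $SL_n$ for every $\ell$.

\subsection{Reduction to Young modules}

Let $\ell$ be rather good, and identify $\NG_\FM$ with $\NG_\KM$. Let $E_a$ be the
label of $a$ in its series. Theorem~\ref{gen}, Corollary~\ref{column} and
unitriangularity give the following.

\begin{theo}\label{young}
For each $\cG$ there is a bijection $b\mapsto Y_b$ from the series of $\cG$ to the
Young modules of $W_\cG$, such that
\[
d_{a,b}=\begin{cases}
[\KM Y_b:E_a]&\text{if $a$ and $b$ are in the same series,}\\
0&\text{otherwise.}\end{cases}
\]
It is the only bijection for which $E_b$ occurs in $\KM Y_b$ for all $b$.\qed
\end{theo}

The uniqueness holds because only one permutation contributes to the determinant
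of a unitriangular matrix. Below we index rows and columns by $\Irr\KM W_\cG$. The
generalized Springer correspondence, which is explicitly known, converts these
indices into pairs.

\subsection{Classical types}

Let $\ell$ be odd, and let $W_\cG=(\ZM/2)^m\rtimes\SG_m$ be of type $B_m$. Clifford
theory gives an equivalence
\[
\mathrm{mod}\text{-}\OM W_\cG\simeq
\bigoplus_{s+t=m}\mathrm{mod}\text{-}\OM[\SG_s\times\SG_t],
\]
under which $E_{\alpha,\beta}$ corresponds to $S^\alpha\boxtimes S^\beta$. Each
standard parabolic subgroup contains a Young subgroup $\SG_\lambda\subset\SG_m$
with index a power of $2$. So every Young module is a summand of the permutation
module on the cosets of some $\SG_\lambda$. This permutation module corresponds to
the sum of the modules $M^{\lambda'}\boxtimes M^{\lambda''}$ over all ways of
writing $\lambda=\lambda'+\lambda''$ as a sum of compositions, where
$M^{\lambda'}$ is the usual permutation module of a symmetric group. Hence the
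Young modules are the modules $Y_{\gamma,\delta}$ corresponding to
$Y^\gamma\boxtimes Y^\delta$, and
\begin{equation}\label{typeB}
d_{(\alpha,\beta),(\gamma,\delta)}=[\alpha:\gamma]\,[\beta:\delta].
\end{equation}

Now let $W_\cG$ be of type $D_m$. Its irreducible characters are indexed by
unordered pairs $\{\alpha,\beta\}$ with $\alpha\ne\beta$, and by symbols
$\alpha^\pm$ with $|\alpha|=m/2$. Under Clifford theory, $\alpha^\epsilon$
corresponds to the representation $S^\alpha\otimes S^\alpha$ of
$\SG_{m/2}\wr\ZM/2$ in which $\ZM/2$ acts by $\epsilon$ times the flip.

Each parabolic subgroup contains, with index a power of $2$, a conjugate of some
$\SG_\lambda$ under the group of type $B_m$. These conjugates are parabolic. So
the Young modules are the summands of the restrictions of the $Y_{\gamma,\delta}$.
Twisting by the character of the quotient of order two exchanges
$Y_{\gamma,\delta}$ and $Y_{\delta,\gamma}$. Hence the restriction is
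indecomposable if $\gamma\ne\delta$. If $\gamma=\delta$ it has two summands, given
by the two extensions of $Y^\gamma\otimes Y^\gamma$ to the wreath product. We
obtain
\begin{equation}\label{typeD}
\begin{aligned}
d_{\{\alpha,\beta\},\{\gamma,\delta\}}
 &=[\alpha:\gamma][\beta:\delta]+[\alpha:\delta][\beta:\gamma],
&d_{\alpha^\epsilon,\{\gamma,\delta\}}&=[\alpha:\gamma][\alpha:\delta],\\
d_{\{\alpha,\beta\},\gamma^\eta}&=[\alpha:\gamma][\beta:\gamma],
&d_{\alpha^\epsilon,\gamma^\eta}
 &=\tfrac12[\alpha:\gamma]\big([\alpha:\gamma]+\epsilon\eta\big).
\end{aligned}
\end{equation}
The first three formulas follow from \eqref{typeB} by restriction. The last is the
dimension of the symmetric or exterior square of
$\Hom(S^\alpha,\KM Y^\gamma)$. In \eqref{typeB} and \eqref{typeD} the diagonal
entries are nonzero, so the columns are labelled as in Theorem~\ref{young}.

\subsection{Exceptional types}

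Let $G$ be exceptional and $\ell$ good. If $\ell\nmid|W_\cG|$, all Young modules
are projective and the matrix of the series is the identity. The remaining cases
are the principal series of $E_6$ ($\ell=5$), $E_7$ ($\ell=5,7$) and $E_8$
($\ell=7$). There $\ell^2\nmid|W|$, and the matrix splits along the blocks of $W$.
A block of defect zero contributes a single entry $1$.

\begin{prop}
In these cases, the matrix of a block of defect one is the decomposition matrix of
that block of $W$, with one column added. This column has a single nonzero entry,
equal to $1$, in the row of the character attached to the largest orbit. The
columns are labelled by the rule of Theorem~\ref{young}.
\end{prop}

\begin{proof}
The characters of $W$ are rational, so the Brauer tree has no exceptional vertex.
The block thus has $\ell$ ordinary characters and $\ell-1$ indecomposable
projective modules, each with two ordinary constituents \cite[Chapter VII]{Fe}. By
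Theorem~\ref{young} it contains $\ell$ Young modules, so exactly one is not
projective. Let $b$ be a pair whose orbit is maximal among those attached to the
block. By unitriangularity $\KM Y_b=E_b$, so $Y_b$ is the non-projective one. In
particular $b$ is unique.
\end{proof}

\subsection{The group $SL_n$ for any prime}

\begin{prop}
Let $G=SL_n$, and let $\ell$ be any prime. Let $\chi$ be a central character over
$\KM$ of order $e$, with reduction $\bar\chi$, and let $\mu$ be a partition of
$n/e$. Then
\[
d_{(\OC_{e\mu},\chi),(\OC_{e\sigma},\bar\chi)}=[\mu:\sigma]
\]
for all partitions $\sigma$ of $n/e$, and the other entries of this row are zero.
\end{prop}

\begin{proof}
For a complex $A$, let $\ch A=\sum_\lambda c_\lambda(A)\,m_\lambda$. Here
$c_\lambda(A)$ is the Euler characteristic of the stalk at
$x_\lambda\in\OC_\lambda$, and $m_\lambda$ is the monomial symmetric function. The
map $\ch$ is compatible with modular reduction. By triangularity it is injective
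on the Grothendieck group of objects with a given central character.

Let $A=\IC(\OC_{e\mu},\chi)$. Take $x_\lambda$ regular in the Lie algebra of
$M=S(\prod_i GL_{\lambda_i})$. The stalk of $\lR_M^GA$ at $x_\lambda$ is
$R\Gamma_c(x_\lambda+\mathfrak u,A)$, where $\mathfrak u$ is the nilpotent radical
of the standard parabolic subalgebra. A central cocharacter of $M$ acts on
$x_\lambda+\mathfrak u$ with $x_\lambda$ as its only fixed point. So this stalk has
Euler characteristic $c_\lambda(A)$.

Orbits have even dimension, so $c_\lambda(A)$ is the rank of $\lR_M^GA$ on the
regular orbit of $M$. This rank is zero unless $e$ divides all the parts of
$\lambda$. In that case, by (L6) and Lusztig's restriction theorem
\cite[8.3]{Lu1}, it is the dimension of the $\SG_{\lambda/e}$-invariants of
$S^\mu$, which is the Kostka number $K_{\mu,\lambda/e}$. Thus
\begin{equation}\label{schur}
\ch\IC(\OC_{e\mu},\chi)=s_\mu(t_1^e,t_2^e,\dots),
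\end{equation}
where $s_\mu$ is the Schur function. We abbreviate the right-hand side as
$s_\mu(t^e)$.

Write $e=f\ell^k$ with $\ell\nmid f$, and let $\chi'$ be the lift of $\bar\chi$ of
order $f$. It is a central character of a quotient of $SL_n$ for which $\ell$ is
rather good. By Theorem~\ref{young}, the decomposition numbers in its series are
the $[\tau:\rho]$. Let $l_\rho$ be the character of $L(\rho)$, so that
$s_\tau=\sum_\rho[\tau:\rho]\,l_\rho$. Applying \eqref{schur} to $\chi'$ and
inverting this unitriangular system, we get
$\ch\IC(\OC_{f\rho},\bar\chi)=l_\rho(t^f)$.

Finally, $L(\ell^k\sigma)$ is the $k$-th Frobenius twist of $L(\sigma)$. Hence
\[
s_\mu(t^e)=\sum_\sigma[\mu:\sigma]\,l_{\ell^k\sigma}(t^f)
=\sum_\sigma[\mu:\sigma]\,\ch\IC(\OC_{e\sigma},\bar\chi),
\]
and the injectivity of $\ch$ gives the result.
\end{proof}

This completes the proof of Theorem~\ref{B}.

\section{Tables}\label{sec:tables}

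Let $\ell=2$. For $SO_5$ and $SO_7$, Theorem~\ref{C} gives the whole decomposition
matrix, part of which is left blank in \cite[Chapter 7]{Ju}. All irreducible local
systems over $\FM$ are constant, so the columns are indexed by orbits. In the
rows, $\varepsilon$ denotes the nontrivial local system.

For $SO_5$, the group $W$ is a $2$-group, so its transitive permutation modules
are indecomposable. The column of $2^21$ is the permutation character on the
cosets of $\SG_2$. The two missing entries are
$d_{(31^2,\varepsilon),\,2^21}=0$ and $d_{5,\,2^21}=1$.

For $SO_7$ the matrix is as follows. Dots are zeros, and the entries in bold are
those missing from \cite{Ju}.
\[
\begin{array}{l|c|ccccccc}
\text{pair}&\text{character}&1^7&2^21^3&31^4&32^2&3^21&51^2&7\\ \hline
1^7&(-,1^3)&1&.&.&.&.&.&.\\
2^21^3&(-,21)&0&1&.&.&.&.&.\\
31^4&(1,1^2)&1&1&1&.&.&.&.\\
31^4,\ \varepsilon&(1^3,-)&1&0&1&.&.&.&.\\
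32^2&(1^2,1)&1&1&2&1&.&.&.\\
3^21&(1,2)&1&1&\mathbf1&1&1&.&.\\
3^21,\ \varepsilon&(-,3)&1&0&\mathbf0&\mathbf0&1&.&.\\
51^2&(2,1)&1&1&\mathbf2&\mathbf1&1&1&.\\
51^2,\ \varepsilon&(21,-)&0&1&\mathbf2&\mathbf1&\mathbf0&1&.\\
7&(3,-)&1&0&\mathbf1&\mathbf1&\mathbf1&1&1
\end{array}
\]
The first two columns are the projective Young modules. The other five are the
permutation characters on the cosets of the parabolic subgroups of types $B_1$,
$A_1\times B_1$, $A_2$, $B_2$ and $B_3$, of degrees $24$, $12$, $8$, $6$ and $1$.

These five modules are indecomposable, as one sees by going from right to left. By
triangularity, a further summand would have to be one of the columns to the right.
By Green's theorem, the rank of a summand is divisible by the $2$-part of the
degree. This leaves only the column $3^21$ as a candidate, inside the modules of
degrees $12$ and $24$. But that column contains the character $(-,3)$, which occurs
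in neither of them.

\end{document}
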